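\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{A Power Gain in Chebyshev's Problem for Every Degree, via Multi-Intensities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\E}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be an irreducible integer polynomial of degree $d\ge2$, let $N$ be
uniform on $\{1,\dots,n\}$, and consider the numbers $\log p/\log n$ as $p$
runs over the prime factors of $f(N)$. By analogy with Billingsley's theorem,
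they are expected to converge to a Poisson-Dirichlet process of total mass
$d$. Direct counting confirms the predicted multi-intensities when the
coordinates sum to less than $1$.

We prove, in every degree, that the prediction also holds in an open region
where the coordinates sum to more than $1$. It follows that $f(N)$ has a prime
factor exceeding $n^{1+c}$ with probability at least $c$, where $c>0$ depends
only on $d$. This answers a question of Erd\H{o}s; in degrees five and above
the best previous bound was $n^{1+o(1)}$. It also follows that, with
probability at least $c$, no prime factor exceeds $n^{d-1-c}$.

The main step is a power saving, in arbitrary degree, for exponential sums over
the roots of $f$ to moduli having three prime factors of suitable sizes.
\end{abstract}

\section{Introduction}

In this paper we compute multi-intensities for the prime factors of a random
polynomial value in a range that direct counting cannot reach. We then use them
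to gain a power in Chebyshev's problem on the largest prime factor of
$f(1)\cdots f(n)$, for all irreducible nonlinear $f$.

Throughout, $f$ is irreducible in $\ZZ[X]$ and has degree $d\ge2$. The random
integer $N$ is uniform on $\{1,\dots,n\}$, and $P^+(m)$ is the largest prime
factor of $|m|$, with $P^+(\pm1)=1$. The result that is simplest to state is
Theorem~\ref{cheb}: \emph{For every $d\ge2$ there is $c=c(d)>0$ such that, for
every such $f$ and all $n\ge n_0(f)$,
\begin{equation}\label{headline}
\PP\bigl(P^+(f(N))>n^{1+c}\bigr)\ge c
\quad\text{and}\quad
\PP\bigl(P^+(f(N))\le n^{d-1-c}\bigr)\ge c .
\end{equation}}

To connect this with Billingsley's theorem \cite{Bill}, let $A_n$ be the
multiset of the numbers $\log p/\log n$, where $p$ runs over the prime factors
of $f(N)$ with multiplicity. One expects that
\begin{equation}\label{MI}
\lim_{n\to\infty}\E\prod_{i=1}^k|A_n\cap I_i|=\prod_{i=1}^k\log\frac{b_i}{a_i}
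\end{equation}
for disjoint intervals $I_i=[a_i,b_i]\subset(0,d)$ with $b_1+\dots+b_k<d$. By
the criterion of Arratia, Kochman and Miller \cite{AKM}, this would give a
Poisson-Dirichlet limit for $A_n$. Bharadwaj and Rodgers \cite{BR} proved the
formula for $b_1+\dots+b_k<1$. In that range the divisors being counted are
smaller than $n$. For a divisor $q>n$, one has to know how often a root of $f$
modulo $q$ falls in the short initial segment $[1,n]$.

The later sections contain
\begin{itemize}
\item a power saving for exponential sums over the roots of $f$ to moduli
$p_1p_2p_3m$, with arbitrary bounded coefficients (Theorem~\ref{weyl});
\item formula \eqref{MI} for boxes near any point with distinct coordinates
summing to $1$, three of which are below $1/(d+3)$, a condition that is
automatic when $k\ge d+5$ (Theorem~\ref{multi}); and
\item the two bounds \eqref{headline} (Theorem~\ref{cheb}).
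\end{itemize}
The full Poisson-Dirichlet law for $f(N)$ remains open.

The problem of bounding $P^+(f(1)\cdots f(n))$ from below began with Chebyshev,
who showed that it grows faster than $n$ for $f=X^2+1$. For general $f$, work
of Nagell \cite{Nagell21}, Erd\H{o}s \cite{Erdos}, and Erd\H{o}s and Schinzel
\cite{ES} led to Tenenbaum's bound $n\exp((\log n)^a)$, valid for every
$a<2-\log4$ \cite{Ten}. Erd\H{o}s asked whether a bound $n^{1+c}$ always holds;
see \cite{Bloom}. Hooley obtained such a bound for quadratics \cite{Hooley67};
see \cite{Meri} for later improvements. Heath-Brown \cite{HB} treated $X^3+2$,
and Ermoshin \cite{Erm} recently treated all monic cubics. Dartyge \cite{Dar},
de la Bret\`eche \cite{dlB}, and Dartyge and Maynard \cite{DM} handled families
of quartics whose Galois group is Klein, cyclic or dihedral. For quartics with
group $A_4$ or $S_4$, and in all higher degrees, Tenenbaum's bound has remained
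the best in the literature. In the other direction, Dartyge, Martin and
Tenenbaum \cite{DMT} showed that $P^+(f(N))\le n^{d-1+\eps}$ with positive
probability. As for the roots themselves, Hooley \cite{Hooley64} proved that
they are equidistributed in every degree, with a saving of a power of the
logarithm.

Our starting point is the method of Hooley \cite{Hooley78} and Heath-Brown
\cite{HB}. The roots $\nu$ to moduli $m$ of size $M$ can be arranged along
lines of length about $M^{1/d}$, and on each line $\nu/m$ is close to a
fraction with a fixed denominator $\Delta$. The unconditional cubic and quartic
results find cancellation modulo $\Delta$. For this, $\Delta$ must split into
small factors a positive proportion of the time. Since $\Delta$ is a form of
degree $d(d-1)/2$ in only $d-1$ variables, that requirement has confined the
method to low degree.

We look for no cancellation among these fractions. Instead we multiply the
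modulus by $g=p_1p_2p_3$, regard the numerator modulo $\Delta$ as unknown, and
remove it by taking a high moment over all its possible values. This costs only
a constant factor, because long sums of reciprocals of the numbers $g$ are well
spread modulo \emph{any} $\Delta$ of polynomial size. What remains on each line
is an exponential sum whose modulus consists of small primes that we have
chosen ourselves.

The individual tools have well-known sources. Passing to a complete high moment
goes back to Burgess \cite{Burgess}. Our count of reciprocals adapts
Karatsuba's method \cite{Kar}, as developed by Bourgain and Garaev \cite{BG}.
The sums along lines are handled by the $q$-analogue of van der Corput's method
\cite{GR,HB}. The last step, from large divisors to large primes, is the
argument of Chebyshev and Erd\H{o}s in the form of \cite[Lemma 2]{HB}. We prove
the versions that we need.

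\section{Background}

\subsection{PD(1) and Its Multi-Intensities}

This subsection is for orientation and is not used in the proofs. The $k$-fold
multi-intensity of a random multiset $A$ assigns the mass $\E\prod_i|A\cap I_i|$
to a box $I_1\times\dots\times I_k$ with disjoint sides. For the
Poisson-Dirichlet process PD(1), its density is $1/(y_1\cdots y_k)$ where
$\sum y_i<1$, and $0$ elsewhere \cite[Section 3.3]{AKM}. Stretching the process
by a factor $d$ gives the same density on $\sum y_i<d$. This is the source of
the prediction \eqref{MI}.

Now take an unstretched PD(1) and adjoin $d-1$ points located at $1$. The
resulting multiset has total mass $d$, and it has the predicted
multi-intensities on every box with $\sum b_i<1$. Yet its largest point is
always $1$. So the limits in the classical range cannot by themselves imply
the first bound in \eqref{headline}.

\subsection{Roots of Polynomial Congruences}

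A \emph{root} is a pair of integers $(m,\nu)$ with $0\le\nu<m$ and
$m\mid f(\nu)$. Let $\rho(m)$ be the number of roots with modulus $m$. The
function $\rho$ is multiplicative, and for primes $p$ we have
\begin{equation}\label{rhobound}
\rho(p)\le d,\qquad \rho(p^j)\ll_f1\quad(j\ge1);
\end{equation}
see \cite[Theorem 54]{NagellBook}. Hence $\rho(m)\ll_{f,\delta}m^{\delta}$ for
every $\delta>0$. We also use the Mertens-type formula \cite{Nagell21}
\begin{equation}\label{mertens}
\sum_{p\le z}\frac{\rho(p)\log p}{p}=\log z+O_f(1).
\end{equation}
By partial summation, it gives for fixed $0<a\le b$
\begin{equation}\label{mertens2}
\lim_{n\to\infty}\sum_{n^a\le p\le n^b}\frac{\rho(p)}p=\log\frac ba .
\end{equation}

\subsection{Two Propositions on Exponential Sums}

We write $e(\theta)=\exp(2\pi i\theta)$. In a congruence modulo $q$, or in a
fraction with denominator $q$, the symbol $\bar a$ denotes the inverse of $a$
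modulo $q$. First we quote Weil's bound; see \cite[Theorem 2]{MM}.

\begin{proposition}\label{weil}
Let $\Phi\in\FF_p(X)$ be nonconstant, with numerator and denominator of degree
at most $E<p$. Then $\sum_x e(\Phi(x)/p)\ll_E\sqrt p$, where $x$ runs over the
elements of $\FF_p$ that are not poles of $\Phi$.
\end{proposition}

For real $\theta$ and $\lambda>0$, put
\[
K(\theta,\lambda)=\#\{j\in\ZZ:\ 0<\theta+j\le\lambda\}.
\]
This is nondecreasing in $\lambda$. As a function of $\theta$ modulo $1$, it is
$\lfloor\lambda\rfloor$ plus the indicator of an arc of length
$\lambda-\lfloor\lambda\rfloor$. The Erd\H{o}s-Tur\'an inequality
\cite[Chapter 1]{Mont} therefore takes the following form.

\begin{proposition}\label{ET}
For real $\theta_1,\dots,\theta_L$, any $\lambda>0$, and any integer $H\ge1$,
\[
\Bigl|\sum_{i=1}^LK(\theta_i,\lambda)-\lambda L\Bigr|
\ll\frac LH+\sum_{h=1}^H\frac1h\Bigl|\sum_{i=1}^Le(h\theta_i)\Bigr|,
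\]
with an absolute implied constant.
\end{proposition}

\section{Cancellation among Roots of Congruences}

We prove three independent ingredients and combine them in
Section~\ref{sectmain}.

\subsection{Sums of Reciprocals}

\begin{lemma}\label{fractions}
Let $U,V\ge1$, let $q$ be a positive integer, and let $\lambda\in\ZZ$. At most
$1+4UV/q$ reduced fractions $u/v$ satisfy $|u|\le U$, $1\le v\le V$ and
$u\equiv\lambda v\pmod q$.
\end{lemma}

\begin{proof}
List the fractions in increasing order. If $u/v$ and $u'/v'$ are consecutive,
then $uv'-u'v$ is a nonzero multiple of $q$. So the triangle with vertices
$(0,0)$, $(v,u)$, $(v',u')$ has area at least $q/2$. These triangles have
disjoint interiors and lie in a rectangle of area $2UV$.
\end{proof}

For $Z\ge2$, a \emph{$Z$-triple} consists of pairwise disjoint sets of primes
$\cP_i\subset(P_i/2,P_i]$, $i=1,2,3$, where
\begin{equation}\label{triple}
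Z\le P_1,\qquad ZP_1\le P_2\le P_3 .
\end{equation}
Given a $Z$-triple, we write
\[
\cG=\{p_1p_2p_3:\ p_i\in\cP_i\},\qquad G=P_1P_2P_3 .
\]

\begin{lemma}\label{recip}
Let $B\ge1$ be an integer and put $r=12B^3$. Take a $Z$-triple, and a positive
integer $q\le Z^B$ divisible by none of its primes. Then the number of
$(g_1,\dots,g_{2r})\in\cG^{2r}$ with
\begin{equation}\label{cong}
\bar g_1+\dots+\bar g_r\equiv\bar g_{r+1}+\dots+\bar g_{2r}\pmod q
\end{equation}
is $O_B(G^{2r}/q)$.
\end{lemma}

\begin{proof}
All implied constants depend only on $B$. Put
$T(t,q)=G^{-1}\sum_{g\in\cG}e(t\bar g/q)$. We shall show that
\begin{equation}\label{kloost}
T(t,q)\ll q^{-1/(8B^3)}\qquad\text{when }\gcd(t,q)=1 .
\end{equation}
This then applies to each divisor of $q$ as well. By orthogonality, the number
of solutions of \eqref{cong} is therefore
\[
\frac{G^{2r}}q\sum_{q'\mid q}\ \sum_{\substack{t\bmod q'\\ \gcd(t,q')=1}}
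|T(t,q')|^{2r}\ll\frac{G^{2r}}q\sum_{q'\ge1}(q')^{-2}\ll\frac{G^{2r}}q .
\]
To prove \eqref{kloost}, write $T=T(t,q)$. We may assume $Z>2B$, since
otherwise $q$ is bounded.

\smallskip\noindent\emph{Case 1: $q\le ZP_1^2$.}
For $i=2,3$, let $w_i(\lambda)$ count the $p\in\cP_i$ with
$\bar p\equiv\lambda\pmod q$. Then $\sum_\lambda w_i(\lambda)^2\le P_i(1+P_i/q)$.
For each fixed $p_1\in\cP_1$, the $q\times q$ matrix with entries
$e(t\bar p_1\lambda\lambda'/q)$ has operator norm $\sqrt q$. Since
$P_2P_3\ge Z^2P_1^2\ge Zq$, we obtain
\[
|T|^2\le q\Bigl(\frac1{P_2}+\frac1q\Bigr)\Bigl(\frac1{P_3}+\frac1q\Bigr)
\le\frac3Z+\frac1q\le4q^{-1/B},
\]
which is enough.

\smallskip\noindent\emph{Case 2: $q>ZP_1^2$.}
Define integers $k$ and $j$ by
\[
P_1^{2k-1}\le(q/Z)^{1/2}<P_1^{2k+1},\qquad P_3^{j-1}<q^{1/2}\le P_3^j .
\]
Then $1\le j,k\le B$. Put $W=P_1^{2k}P_2$, so that
$W\ge ZP_1^{2k+1}>(qZ)^{1/2}$.

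Let $w(\lambda)$ count the tuples $(p_2,\pi_1,\dots,\pi_{2k})$, with
$p_2\in\cP_2$ and with distinct $\pi_i\in\cP_1$, for which
\[
\frac1{p_2}\Bigl(\frac1{\pi_1}+\dots+\frac1{\pi_k}
-\frac1{\pi_{k+1}}-\dots-\frac1{\pi_{2k}}\Bigr)
\]
is congruent to $\lambda$ modulo $q$. In lowest terms, this rational number has
numerator at most $2kP_1^{2k-1}$ in absolute value, and denominator at most
$W$. The primes of $\cP_1$ dividing its denominator are exactly the $\pi_i$.
Once their order is chosen, the value of the number determines $p_2$. So each
rational number comes from at most $(2k)!$ tuples, and Lemma~\ref{fractions}
gives
\begin{equation}\label{wbound}
\frac{w(\lambda)}W\ll\frac1W+\frac{P_1^{2k-1}}q\ll(qZ)^{-1/2}.
\end{equation}

Next let $w'(\lambda)$ count the $j$-tuples from $\cP_3$, repetitions allowed,
whose reciprocals have sum congruent to $\lambda$. Every prime in such a tuple
exceeds $j$, and so divides the reduced denominator of the sum. Thus each
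rational number comes from at most $j^j$ tuples. Lemma~\ref{fractions}, with
$U=jP_3^{j-1}$ and $V=P_3^j$, gives
\[
\frac{w'(\lambda)}{P_3^{j}}\ll \frac1{P_3^{j}}+\frac{P_3^{j-1}}q\ll q^{-1/2}.
\]
Hence the function
$\phi(\lambda)=P_3^{-1}\sum_{p_3\in\cP_3}e(t\lambda\bar p_3/q)$ satisfies
\begin{equation}\label{phibound}
\sum_{\lambda\bmod q}|\phi(\lambda)|^{2j}
=qP_3^{-2j}\sum_{\lambda\bmod q}w'(\lambda)^2\ll q^{1/2}.
\end{equation}

By H\"older's inequality,
\[
|T|^{2k}\le\frac1{P_2P_3}\sum_{p_2,p_3}
\Bigl|\frac1{P_1}\sum_{p_1}e\Bigl(\frac{t\,\overline{p_1p_2p_3}}q\Bigr)\Bigr|^{2k}
\le\sum_{\lambda\bmod q}\frac{w(\lambda)}W|\phi(\lambda)|
+O\Bigl(\frac1{P_1}\Bigr).
\]
Here we expanded the power, and the error term accounts for tuples with a
repeated prime. Since $\sum_\lambda w(\lambda)\le W$, H\"older's inequality
together with \eqref{wbound} and \eqref{phibound} bounds the last sum by
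\[
\Bigl(\sum_{\lambda\bmod q}\frac{w(\lambda)}W|\phi(\lambda)|^{2j}\Bigr)^{1/(2j)}
\ll Z^{-1/(4j)}.
\]
Therefore $T\ll Z^{-1/(8jk)}\le q^{-1/(8B^3)}$.
\end{proof}

\subsection{Short Sums with Periodic Factors}

\begin{lemma}\label{vdc}
Let $E\ge1$ and $s\ge0$ be integers, let $Z\ge2$, and let $p$ be a prime with
$Z/2\le p\le Y/Z$. Let $\Phi\in\FF_p(X)$ be nonzero, vanish at infinity, and
have denominator of degree at most $E$. Let $\psi,u_1,\dots,u_s$ be functions
on $\ZZ$ of modulus at most $1$, such that
\begin{itemize}
\item $\psi$ has period $p$, and $\psi(x)=e(\Phi(x)/p)$ outside at most $E$
residue classes, among which are the poles of $\Phi$ in $\FF_p$;
\item each $u_i$ has a period $q_i\le Y/Z$ with $p\nmid q_i$.
\end{itemize}
Then, for every set $J$ of at most $3Y$ consecutive integers,
\[
\sum_{x\in J}\psi(x)u_1(x)\cdots u_s(x)\ll_{E,s}YZ^{-2^{-s-1}}.
\]
\end{lemma}

\begin{proof}
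Call the sum $S$. We use induction on $s$, for all $E$ at once. We may assume
$p>E$, since otherwise $Z\le2E$ and the bound is trivial. If $s=0$, split $J$
into complete periods and a remainder. Proposition~\ref{weil} gives
$S\ll Yp^{-1/2}+p\ll YZ^{-1/2}$.

Let $s\ge1$. Put $H=\lfloor Z/2\rfloor$ and $U=1_J\,\psi\,u_1\cdots u_{s-1}$.
By the periodicity of $u_s$,
\[
S=\frac1H\sum_xu_s(x)\sum_{h=1}^HU(x+hq_s).
\]
At most $4Y$ values of $x$ contribute, so the Cauchy-Schwarz inequality gives
\[
|S|^2\le\frac{4Y}{H^2}\sum_{h,h'=1}^H
\Bigl|\sum_xU\bigl(x+(h-h')q_s\bigr)\overline{U(x)}\Bigr| .
\]
The terms with $h=h'$ contribute $O(Y^2/Z)$.

If $h\ne h'$, then $b=(h-h')q_s$ is not divisible by $p$. The function
$\Phi(X+b)-\Phi(X)$ vanishes at infinity and has denominator of degree at most
$2E$. It is nonzero: $\Phi$ has a finite pole in the algebraic closure of
$\FF_p$, and invariance under translation by $b$ would produce $p>E$ poles. The
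inner sum therefore has the form in the lemma, with parameters $2E$ and $s-1$,
interval $J\cap(J-b)$, and periodic factors $u_i(x+b)\overline{u_i(x)}$. By
induction, $|S|^2\ll Y^2Z^{-2^{-s}}$.
\end{proof}

\subsection{Placing the Roots on Lines}

\begin{lemma}\label{lines}
Let $M\ge1$, $Y=M^{1/d}$ and $D=d(d-1)/2$. To each integer vector
$\bv\in[-Y,Y]^{d-1}$ one can attach an integer $\Delta\ge0$, a monic
$F\in\ZZ[X]$ of degree $d$, and an $R\in\ZZ[X]$ of degree less than $d$, with
the following properties. The implied constants depend only on $f$.
\begin{enumerate}
\item[(a)] $\Delta\ll Y^D$, and $R(x)\ll Y^D$ for $|x|\le Y$.
\item[(b)] $\Delta\ge Y^{D-1}$ for all but $O(Y^{d-1-1/D})$ vectors $\bv$.
\item[(c)] $R$ is nonconstant modulo every prime not dividing $\Delta$.
\item[(d)] For each root $(m,\nu)$ with $M/2<m\le M$, there are a vector $\bv$
and integers $x,\ell$, with $|x|\le Y$ and $0<|\ell|\ll1$, such that
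\[
F(x)=\ell m\qquad\text{and}\qquad\Delta\nu\equiv R(x)\pmod m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_d$ be the leading coefficient of $f$. The polynomial
$f^*(X)=f_d^{d-1}f(X/f_d)$ is monic, integral and irreducible. Let
$\omega=\omega_1,\dots,\omega_d$ be its complex zeros. Given
$\bv=(v_1,\dots,v_{d-1})$, put
\[
\beta_i=v_1\omega_i+\dots+v_{d-1}\omega_i^{d-1},\qquad\beta=\beta_1,\qquad
F(X)=\prod_{i=1}^d(X-\beta_i).
\]
Let $\Gamma$ be the integer matrix whose row $j$, for $0\le j<d$, expresses
$\beta^j$ in the basis $1,\omega,\dots,\omega^{d-1}$. The entries of that row
are $O(Y^j)$, so $\det\Gamma\ll Y^D$. Multiplying by the adjugate of $\Gamma$
gives
\begin{equation}\label{adj}
(\det\Gamma)\,\omega=R(\beta),\qquad R(X)=\sum_{j=0}^{d-1}r_jX^j,
\end{equation}
where the cofactors $r_j$ are integers of size $O(Y^{D-j})$. Put
$\Delta=f_d\det\Gamma$. If this is negative, we change the signs of both
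$\Delta$ and $R$ at the end. Part (a) is now clear.

Comparing Vandermonde determinants, we find
\[
\det\Gamma=\prod_{i<j}\frac{\beta_j-\beta_i}{\omega_j-\omega_i}.
\]
Each of the $D$ factors equals $v_1$ plus a complex linear form in
$v_2,\dots,v_{d-1}$. If $|\Delta|<Y^{D-1}$, some factor has modulus less than
$Y^{1-1/D}$. Given the other coordinates, this leaves $O(Y^{1-1/D})$ choices
for $v_1$, which proves (b).

If $R$ is constant modulo $p$, then \eqref{adj} puts $(\det\Gamma)\omega$ in
$\ZZ+p\ZZ[\omega]$. Since $d\ge2$, we may compare coefficients of $\omega$ to
get $p\mid\det\Gamma$. This proves (c).

For (d), note that $(\lfloor Y\rfloor+1)^d>m$. By the pigeonhole principle,
there is a nonzero integer vector $(x,\bv)\in[-Y,Y]^d$ with
\[
x\equiv v_1(f_d\nu)+\dots+v_{d-1}(f_d\nu)^{d-1}\pmod m .
\]
Since $m\mid f^*(f_d\nu)$, there is a ring homomorphism
$\ZZ[\omega]\to\ZZ/m\ZZ$ sending $\omega$ to $f_d\nu$, and hence $\beta$ to
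$x$. Applied to \eqref{adj}, it gives $\Delta\nu\equiv R(x)$. Applied to
$F(\beta)=0$, it gives $m\mid F(x)$. Finally, $F(x)$ is the norm of the nonzero
number $x-\beta$, so $0<|F(x)|\ll Y^d<2m$.
\end{proof}

\subsection{The Main Estimate}\label{sectmain}

Two roots $(m,\nu)$ and $(g,\mu)$ with $\gcd(m,g)=1$ determine a root
$(mg,\xi)$, through $\xi\equiv\nu\pmod m$ and $\xi\equiv\mu\pmod g$. For
$0<\eps<1$, set
\begin{equation}\label{delta}
B=\lceil d/\eps\rceil,\qquad r=12B^3,\qquad
\delta=\delta(d,\eps)=\frac{\eps}{r\,2^{6r+2}} .
\end{equation}

\begin{theorem}\label{weyl}
Let $0<\eps<1$ and $Z=M^\eps\ge2$, and take a $Z$-triple with
$P_3\le M^{1/d}/Z$. Then, for all complex coefficients with
$|\gamma(g,\mu)|\le1$ and all integers $1\le h\le Z/2$,
\begin{equation}\label{weylbound}
\sum_{\substack{(m,\nu)\\ M/2<m\le M}}\Biggl|
\sum_{\substack{(g,\mu)\\ g\in\cG,\ \gcd(g,m)=1}}
\gamma(g,\mu)\,e\Bigl(\frac{h\xi}{mg}\Bigr)\Biggr|
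\ll_{f,\eps}M^{1-\delta}G,
\end{equation}
where both sums run over roots.
\end{theorem}

\begin{proof}
Implied constants may depend on $f$ and $\eps$, and we may assume that $M$ is
large. Put $Y=M^{1/d}$. Every prime of the triple lies in $(Z/2,Y/Z]$, and the
inner sum in \eqref{weylbound} has at most $d^3G$ terms.

\smallskip\noindent\emph{Step 1: Passing to lines.}
Assign to each root $(m,\nu)$ one choice of $(\bv,x,\ell)$ from
Lemma~\ref{lines}(d). That choice determines $m$, so it is assigned to at most
$\rho(m)\ll M^\delta$ roots. By Lemma~\ref{lines}(b), the roots for which
$\Delta<Y^{D-1}$ contribute
\[
\ll M^\delta\,Y^{d-1/D}G\le M^{1-\delta}G,
\]
since $2\delta\le1/r\le1/(dD)$.

There are $O(Y^{d-1})$ pairs $(\bv,\ell)$ with $\Delta\ge Y^{D-1}$. Fix one of
them. It suffices to show that the roots assigned to it contribute
$O(YGM^{-\delta})$.

By Lemma~\ref{lines}(a) we have $1\le\Delta\le M^d\le Z^B$. So only $O(1)$
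primes of the triple divide $\Delta$. Delete these, and let $\cG'$ be the set
of products of the remaining $Z$-triple. This changes each inner sum by
$O(G/Z)$. No prime of the triple divides $h\ell$.

\smallskip\noindent\emph{Step 2: Splitting the phase.}
Let $(m,\nu)$ be assigned to $(\bv,x,\ell)$, and write
$\Delta\nu=R(x)+mt_0$. The integer $t_0$ does not depend on $(g,\mu)$.

Suppose that $g\in\cG'$ is coprime to $m$, or equivalently to $F(x)=\ell m$.
Since $\xi\equiv\nu\pmod m$, the number $z=(\Delta\xi-R(x))/m$ is an integer,
and
\[
z\equiv t_0\pmod\Delta,\qquad
z\equiv\ell\bigl(\Delta\mu-R(x)\bigr)\overline{F(x)}\pmod g .
\]
Moreover,
\[
\frac\xi{mg}=\frac z{\Delta g}+\frac{R(x)}{\Delta mg}
\equiv\frac{z\bar g}\Delta+\frac{z\bar\Delta}g+\frac{R(x)}{\Delta mg}\pmod1 .
\]
The last term is $O(Y/(MG))$, so $h$ times it is $O(1/Z)$.

For every integer $x$, define
\[
\Psi_{g,\mu}(x)=
e\Bigl(\frac{h\ell\,(\Delta\mu-R(x))\,\overline{\Delta F(x)}}g\Bigr)
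\quad\text{if }\gcd(g,F(x))=1,
\]
and $\Psi_{g,\mu}(x)=0$ otherwise. For $t$ modulo $\Delta$, define
\[
S(x,t)=\sum_{\substack{(g,\mu)\\ g\in\cG'}}
\gamma(g,\mu)\,e\Bigl(\frac{t\bar g}\Delta\Bigr)\Psi_{g,\mu}(x).
\]
We have shown that the inner sum belonging to $(m,\nu)$ equals
$S(x,ht_0)+O(G/Z)$. Each $x$ is used by $O(M^\delta)$ roots, and
$1/Z\le M^{-2\delta}$. So it remains to prove that
\begin{equation}\label{goal}
\sum_{|x|\le Y}\ \max_{t\bmod\Delta}|S(x,t)|\ll YGM^{-2\delta}.
\end{equation}

\smallskip\noindent\emph{Step 3: Removing $t$.}
Consider the moment
\[
V=\sum_{|x|\le Y}\ \sum_{t\bmod\Delta}|S(x,t)|^{2r}.
\]
Expanding the power and summing over $t$, we get
\begin{equation}\label{moment}
V\le\Delta\sum_{(g_1,\mu_1),\dots,(g_{2r},\mu_{2r})}
\Bigl|\sum_{|x|\le Y}\ \prod_{i=1}^r\Psi_{g_i,\mu_i}(x)
\prod_{i=r+1}^{2r}\overline{\Psi_{g_i,\mu_i}(x)}\Bigr|,
\end{equation}
where the $g_i\in\cG'$ satisfy \eqref{cong} with $q=\Delta$, and the bar over
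$\Psi$ denotes complex conjugation. By Lemma~\ref{recip} and \eqref{rhobound},
the outer sum has $O(G^{2r}/\Delta)$ terms.

Call a term \emph{degenerate} if no prime of $\cP_1$ divides exactly one of the
$g_i$. A degenerate term involves at most $r$ different primes of $\cP_1$, so
there are $O(G^{2r}P_1^{-r})$ such terms. Their contribution to \eqref{moment}
is
\[
\ll\Delta YG^{2r}Z^{-r}\le YG^{2r}Z^{B-r}\le YG^{2r}Z^{-1}.
\]

\smallskip\noindent\emph{Step 4: Summing along the line.}
By the Chinese remainder theorem, $\Psi_{g,\mu}$ is a product of three
functions, one for each prime $p\mid g$. The factor belonging to $p$ has period
$p$ and vanishes when $p\mid F(x)$. Otherwise it equals $e(\Phi(x)/p)$, where
\[
\Phi(X)=\frac{h\ell}{\Delta\,(g/p)}\cdot\frac{\Delta\mu-R(X)}{F(X)}\in\FF_p(X).
\]
This rational function is nonzero, by Lemma~\ref{lines}(c). It vanishes at
infinity, because $F$ is monic of degree $d>\deg R$.

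In a nondegenerate term, choose a prime $p\in\cP_1$ dividing exactly one $g_i$.
The summand in $x$ is then one factor belonging to $p$, possibly conjugated,
multiplied by $6r-1$ factors whose periods are primes different from $p$.
Lemma~\ref{vdc}, with $E=d$ and $s=6r-1$, shows that the sum over $x$ is
$O(YZ^{-2^{-6r}})$.

Hence $V\ll YG^{2r}Z^{-2^{-6r}}$. By H\"older's inequality, the left side of
\eqref{goal} is at most
\[
(3Y)^{1-1/(2r)}V^{1/(2r)}\ll YG\,Z^{-2^{-6r}/(2r)}=YGM^{-2\delta}.
\]
This proves \eqref{goal}, and with it the theorem.
\end{proof}

\section{Multi-Intensities for Polynomial Values}

\subsection{The Classic Range}

We begin by expressing the multi-intensities in terms of roots.

\begin{lemma}\label{setup}
Let $I_i=[a_i,b_i]\subset(0,1)$, $i=1,\dots,k$, be fixed disjoint intervals.
Let $\cQ$ be the set of products $p_1\cdots p_k$ of primes
$p_i\in[n^{a_i},n^{b_i}]$. Then, as $n\to\infty$,
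\begin{equation}\label{asroots}
\E\prod_{i=1}^k|A_n\cap I_i|
=\frac1n\sum_{\substack{(q,\xi)\\ q\in\cQ}}
K\Bigl(\frac\xi q,\frac nq\Bigr)+o(1),
\end{equation}
where the sum runs over roots, and
\begin{equation}\label{mainterm}
\sum_{q\in\cQ}\frac{\rho(q)}q=\prod_{i=1}^k\log\frac{b_i}{a_i}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
The elements of $A_n$ sum to at most $d+o(1)$, so $\prod_i|A_n\cap I_i|$ is
bounded. By \eqref{rhobound}, the probability that $p^2\mid f(N)$ for some
prime $p\in[n^{a_i},n^{b_i}]$ is at most
\[
\sum_{n^{a_i}\le p\le n^{b_i}}\rho(p^2)\Bigl(\frac1{p^2}+\frac1n\Bigr)
\ll n^{-a_i}+n^{b_i-1}=o(1).
\]
Outside these $k$ events, $\prod_i|A_n\cap I_i|$ is the number of $q\in\cQ$
dividing $f(N)$. The number of integers in $[1,n]$ congruent to $\xi$ modulo
$q$ is $K(\xi/q,n/q)$, which gives \eqref{asroots}. Formula \eqref{mainterm}
follows from \eqref{mertens2} and multiplicativity.
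\end{proof}

The trivial estimate $K(\theta,\lambda)=\lambda+O(1)$ now gives \eqref{MI} with
an additional error $O(n^{b_1+\dots+b_k-1})$. This recovers the known range
$\sum b_i<1$. To go further, we let the errors cancel.

\subsection{The New Range}

\begin{theorem}\label{multi}
Let $k\ge4$, and let $0<y_1<y_2<\dots<y_k$ satisfy
\[
y_1+\dots+y_k=1,\qquad y_3<\frac1{d+3}.
\]
Then there is $\eta>0$, depending only on $d$ and the $y_i$, such that
\eqref{MI} holds for all closed intervals $I_i\subset[y_i-\eta,y_i+\eta]$.
\end{theorem}

\begin{proof}
Put $\sigma=y_4+\dots+y_k$. Then $\sigma>1-3y_3>dy_3$, so
\[
\kappa=\min\Bigl(y_1,\ \min_{i<k}(y_{i+1}-y_i),\ \frac\sigma d-y_3\Bigr)
\]
is positive. With $\delta(d,\eps)$ as in \eqref{delta}, set
\begin{equation}\label{eta}
\eps=\frac\kappa4,\qquad\delta=\delta(d,\eps),\qquad
\eta=\frac{\sigma\delta}{4k}.
\end{equation}
Since $\delta\le\eps$, we have $k\eta\le\kappa/16$. In particular the $I_i$ are
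disjoint subintervals of $(0,1)$, and Lemma~\ref{setup} applies.

Write each $q\in\cQ$ as $p_1p_2p_3m$, with $m=p_4\cdots p_k$. Put
$\tau=1/\log n$, and cut the positive reals into intervals $(U/(1+\tau),U]$ at
the powers of $1+\tau$. Sort the elements of $\cQ$ into \emph{cells}, according
to the intervals that contain $p_1,p_2,p_3$ and $m$. There are $O(\log^8n)$
nonempty cells. Within a cell these four variables range independently, and $m$
is coprime to $p_1p_2p_3$.

Fix a nonempty cell, with right endpoints $P_1,P_2,P_3,M$. Then
\[
\Bigl|\frac{\log P_i}{\log n}-y_i\Bigr|\le\eta+o(1),\qquad
\Bigl|\frac{\log M}{\log n}-\sigma\Bigr|\le(k-3)\eta+o(1).
\]
For large $n$ it follows that $n^{\sigma/2}\le M\le n$, and that each of
\[
P_1,\qquad P_2/P_1,\qquad P_3/P_2,\qquad M^{1/d}/P_3
\]
is at least $n^{\kappa/2}$. Since $Z=M^\eps\le n^{\kappa/4}$, the ranges of
$p_1,p_2,p_3$ form a $Z$-triple with $P_3\le M^{1/d}/Z$.

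Let $L$ be the number of roots $(q,\xi)$ with $q$ in the cell, so that
$L\le d^kMG$. Theorem~\ref{weyl}, with $\gamma=1$, bounds the sum of
$e(h\xi/q)$ over these roots by $O(M^{1-\delta}G)$ for $1\le h\le Z/2$. By
Proposition~\ref{ET} with $H=\lfloor Z/2\rfloor$,
\begin{equation}\label{cell}
\sum_{(q,\xi)}K(\xi/q,\lambda)=\lambda L+O(M^{1-\delta}G\log n),
\end{equation}
uniformly in $\lambda>0$. As $MG\ll n^{1+k\eta}$ and
$M^\delta\ge n^{\sigma\delta/2}=n^{2k\eta}$, the error is
$O(n^{1-k\eta}\log n)$.

Throughout the cell, $n/q$ lies between $\lambda_0=n/(MG)$ and
$(1+\tau)^4\lambda_0$. Apply \eqref{cell} at both of these values, and use the
monotonicity of $K$. This gives
\[
\sum_{(q,\xi)}K\Bigl(\frac\xi q,\frac nq\Bigr)
=(1+O(\tau))\,n\sum_q\frac{\rho(q)}q+O(n^{1-k\eta}\log n),
\]
with $q$ running over the cell. The last error terms sum to $o(n)$ over all
cells. The theorem now follows from \eqref{asroots} and \eqref{mainterm}.
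\end{proof}

For large $k$, the formula therefore extends across the whole face
$\sum y_i=1$, away from the diagonals.

\begin{corollary}
Let $k\ge d+5$. There is an open set $\Omega\subset(0,1)^k$, depending only on
$d$ and $k$, with the following two properties. It contains every point of
$(0,1)^k$ whose coordinates are distinct and sum to at most $1$, and \eqref{MI}
holds for every closed box $I_1\times\dots\times I_k\subset\Omega$.
\end{corollary}

\begin{proof}
If the coordinates sum to $1$, the third smallest is less than
$1/(k-2)\le1/(d+3)$. By Theorem~\ref{multi}, or by the classic range, each
point in question thus has an open neighborhood that avoids the diagonals and
in which \eqref{MI} holds for all closed boxes. Let $\Omega$ be the union of
these neighborhoods.

By compactness, a closed box in $\Omega$ can be cut into finitely many boxes,
each lying in one neighborhood. Both sides of \eqref{MI} add up under this
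subdivision, since a fixed cut point belongs to $A_n$ with probability $o(1)$.
\end{proof}

\section{Polynomial Values with Large or Small Greatest Prime Factor}

\subsection{A Large Divisor Made of Small Primes}

\begin{lemma}\label{divisor}
There is $\eta=\eta(d)\in(0,1)$, with $\eta\ge\exp(-O(d^6))$, for which the
following holds. Let $\cE_n$ be the event that $f(N)$ has a divisor
$q\ge n^{1+2\eta}$ with $P^+(q)\le n^{1-\eta}$. Then
\[
\liminf_{n\to\infty}\PP(\cE_n)\ge\Bigl(\frac\eta{20d^2}\Bigr)^4 .
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{multi} with $k=4$ and
\[
(y_1,y_2,y_3,y_4)=\Bigl(\frac1{9d},\ \frac2{9d},\ \frac3{9d},\
1-\frac2{3d}\Bigr).
\]
Here $\kappa=1/(9d)$. By \eqref{delta} and \eqref{eta} we have $B=36d^2$, and
hence $\eta\ge\exp(-O(d^6))$. Also $y_4+\eta\le1-\eta$.

Take $I_i=[y_i+\eta/2,\,y_i+\eta]$. If $A_n$ meets all four intervals, the
product of the corresponding four primes shows that $\cE_n$ occurs. For large
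$n$ we have $|A_n\cap I_i|\le(d+o(1))/y_1\le10d^2$. Also
$\log(b_i/a_i)\ge(b_i-a_i)/b_i\ge\eta/2$. Therefore
\[
(10d^2)^4\,\PP(\cE_n)\ge\E\prod_{i=1}^4|A_n\cap I_i|\ge(\eta/2)^4-o(1).
\qedhere
\]
\end{proof}

\subsection{Chebyshev's Problem}

\begin{theorem}\label{cheb}
For every $d\ge2$ there is $c=c(d)>0$ with the following property. If
$f\in\ZZ[X]$ is irreducible of degree $d$ and $n\ge n_0(f)$, then
\[
\PP\bigl(P^+(f(N))>n^{1+c}\bigr)\ge c
\quad\text{and}\quad
\PP\bigl(P^+(f(N))\le n^{d-1-c}\bigr)\ge c .
\]
One may take $c=\exp(-Cd^6)$, with $C$ an absolute constant. In particular,
$P^+(f(1)\cdots f(n))>n^{1+c}$ for all $n\ge n_0(f)$.
\end{theorem}

\begin{proof}
Take $\eta$ and $\cE_n$ from Lemma~\ref{divisor}, and put
\[
c=\frac1{3d}\Bigl(\frac\eta{20d^2}\Bigr)^4 .
\]
Then $\exp(-O(d^6))\le c\le\eta$, and $\PP(\cE_n)\ge3dc-o(1)$. Both assertions
only become weaker if $c$ is decreased. Choose $C_0\ge1$ so that
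$|f(j)|\le(C_0n)^d$ whenever $1\le j\le n$.

On $\cE_n$, and for large $n$, the cofactor $|f(N)|/q$ is at most
$n^{d-1-\eta}$, while $P^+(q)\le n^{1-\eta}\le n^{d-1-\eta}$. This proves the
second assertion.

For the first, call a prime \emph{large} if it exceeds $C_0n$. Counting
multiplicity, $f(N)$ always has at most $d-1$ large prime factors. On $\cE_n$
it has at most $d-2$, because they all divide the cofactor.

Let $S_n$ be the sum of $\log p/\log n$ over the large prime factors of $f(N)$,
with multiplicity. Since $|f(j)|\gg j^d$ for all integers $j\ge1$, we have
$\E\log|f(N)|\ge d\log n-O(1)$. By \eqref{rhobound}, \eqref{mertens} and the
bound $\pi(z)\ll z/\log z$, the primes that are not large contribute at most
\[
\sum_{p\le C_0n}\log p\sum_{\substack{j\ge1\\ p^j\le(C_0n)^d}}
\rho(p^j)\Bigl(\frac1{p^j}+\frac1n\Bigr)\le\log n+O(1)
\]
to this expectation. Hence
\begin{equation}\label{meanS}
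\E S_n\ge d-1-o(1).
\end{equation}

Let $\cB_n$ be the event $P^+(f(N))>n^{1+c}$. Outside $\cB_n$, each large prime
factor contributes at most $1+c$ to $S_n$. For large $n$ we also have
$S_n\le d+1$ always. Thus
\[
S_n\le(1+c)\bigl(d-1-1_{\cE_n}\bigr)+(d+1)\,1_{\cB_n}.
\]
Taking expectations and using \eqref{meanS}, we obtain
\[
(d+1)\,\PP(\cB_n)\ge\PP(\cE_n)-(d-1)c-o(1)\ge(2d+1)c-o(1).
\]
So $\PP(\cB_n)\ge c$ for all large $n$.
\end{proof}

\noindent\emph{Remark.}
We have not tried to optimize $c$. For polynomials such as $X^2+1$ and $X^3+2$,
the explicit exponents in \cite{Meri,HB} are far better than ours.

\section*{Keywords}
\raggedright\ttfamily
Chebyshev's problem, Billingsley, Poisson-Dirichlet, largest prime factor,
polynomial congruences, exponential sums

\end{document}
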